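\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title[Explicit Dimension Reduction in the Trace Norm]{Explicit Linear
Dimension Reduction\\ in the Trace Norm for Low-Rank Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $d\times d$ matrix that is close to rank $r$ can be recovered
approximately from about $rd$ linear measurements.  We ask for two
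properties of the measurements.
\begin{itemize}
\item {\bf Explicitness.} A deterministic polynomial-time algorithm
  should list them.
\item {\bf Stability.} They should work for every matrix, with an error
  governed by its distance from rank $r$ and by the noise in the data.
\end{itemize}
Random measurements are stable.  Algebraic constructions are explicit,
but they come without comparable error bounds.

We obtain both properties, for every rank, with
$rd\exp(O((\log\log d)^3))$ measurements.  Each one is the expectation of
a Pauli operator, and the error caused by the tail of the matrix has the
same order as for Gaussian measurements.  A slightly larger sketch can be
decoded in time $d^{1+o(1)}\poly(r)$.  The method resembles, in noncommutative form,
the hashing and isolation in the Chaining Pursuit algorithm of Gilbert,
Strauss, Tropp and Vershynin.

The construction also maps all rank-$r$ matrices linearly into matrices
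of side $\sqrt{rd}\,d^{o(1)}$ while nearly preserving the trace norm.  It
yields an explicit subspace of $\CC^d\otimes\CC^d$ of dimension
$d^{2-o(1)}$ in which every state has entanglement $(1-o(1))\log d$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M_d$ be the space of complex $d\times d$ matrices, and let
$\norm{X}_p$ be the $\ell_p$ norm of the singular values of $X$.  Thus
$\norm{X}_1$ is the trace norm and $\norm{X}_2$ is the Frobenius norm.
A linear map $\Psi:M_d\to M_{d'}$ is a dimension reduction with error
$\eps$ for a class of matrices if every member $X$ satisfies
\begin{equation}\label{eq:embed}
 (1-\eps)\norm{X}_1\le\norm{\Psi(X)}_1\le\norm{X}_1 .
\end{equation}
General finite sets have no good dimension reduction in
$\ell_1$~\cite{BC05} or in the trace norm~\cite{NPS18}.  In $\ell_1$, the
sparse vectors are an important exception.  Gilbert, Strauss, Tropp and
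Vershynin~\cite{GSTV06} hash the coordinates into buckets, at a geometric
sequence of scales.  They show that one short list of hash functions
isolates most of the spikes of every signal and spreads out its noise.
Stable recovery and dimension reduction follow together.

For matrices, low rank takes the place of sparsity.  Random maps give
dimension reduction~\cite{HMS11} and stable
recovery~\cite{RFP10,CP11,Liu11}, but no efficient test is known that
certifies a given draw.  This leaves two questions.
\begin{enumerate}
\item Is there an explicit dimension reduction for the matrices of rank
  $r$ whose target has dimension close to $rd$?
\item Is there an explicit list of close to $rd$ measurements from which
  every nearly rank-$r$ matrix can be recovered stably?
\end{enumerate}
One cannot go below $rd$, because the matrices supported on $r$ fixed
rows form a subspace of that dimension.

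We answer both questions up to a factor $d^{o(1)}$.  Throughout,
$d=2^n\ge4$, $1\le r\le d$, and logarithms are binary.  Other sizes are
handled by padding with zeros.  \emph{Explicit} means computable
deterministically in time polynomial in the dimensions involved.

\begin{thm}\label{thm:embed}
For $0<\eps<1$ there is an explicit completely positive, trace-preserving
map $\Psi:M_d\to M_{d'}$ that satisfies \eqref{eq:embed} for every $X$ of
rank at most $r$, where
\[
 d'\le\sqrt{rd}\,\exp\bigl(O(\log^3(2n/\eps))\bigr).
\]
\end{thm}

A leading application of low-rank recovery is quantum state tomography.
There $X$ is the density matrix of $n$ qubits, and the available
measurements are the numbers $\tr(PX)$, where $P$ is a tensor product of
Pauli matrices~\cite{GLFBE10}.  Our main result selects these operators
without randomness.  Let $X_r$ be a best rank-$r$ approximation of $X$.

\begin{thm}\label{thm:main}
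There are explicit Pauli operators $P_1,\dots,P_M$ and weights $c_i>0$,
with
\[
 M\le rd\,\exp\bigl(O((\log\log d)^3)\bigr)
 \qquad\text{and}\qquad \textstyle\sum_i c_i^2=d,
\]
such that $\Phi X=(c_i\tr(P_iX))_{i\le M}$ has the following property.
Let $X\in M_d$ be arbitrary, and suppose that
$\norm{y-\Phi X}_2\le\eta$.  If $\widehat X$ minimizes $\norm{Z}_1$
subject to $\norm{y-\Phi Z}_2\le\eta$, then
\[
 \norm{X-\widehat X}_2\le\frac{\norm{X-X_r}_1}{\sqrt r}+24\,\eta\log d .
\]
\end{thm}

The normalization agrees with the customary weights $\sqrt{d/M}$ for
random Pauli measurements.  The decoder in Theorem~\ref{thm:main} is a
semidefinite program.  When $r$ is small, we can also decode in much less
time than it takes to write down $X$.

\begin{thm}\label{thm:fast}
There is an explicit list of $rd\exp(O((\log\log d)^4))$ Pauli operators,
each diagonal in one of $r\exp(O((\log\log d)^4))$ explicit orthonormal
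bases, with the following property.  Given their expectations in any
$X\in M_d$, and numbers $B\ge\norm{X}_1$ and $0<\eta\le B/2$, a randomized
algorithm returns a factored matrix $\widehat X$ of rank at most $r$.
With probability at least $1-d^{-3}$,
\[
 \norm{X-\widehat X}_1\le C\bigl(\norm{X-X_r}_1+\eta\bigr),
\]
where $C$ is an absolute constant.  The algorithm uses
$d^{1+o(1)}\poly(r,\log(B/\eta))$ operations.
\end{thm}

Here we count arithmetic operations, and we charge $\poly(k)$ for the
singular value decomposition of a $k\times k$ matrix.

The same construction addresses a question about entanglement.  Random
subspaces of nearly full dimension consist entirely of nearly maximally
entangled states~\cite{HHL04,HLW06}.  To our knowledge, no explicit
example has been given.

\begin{thm}\label{thm:entangled}
Let $q=2^a\ge2$ and $0<\eps<1$.  For some
$q'\le q\exp(O(\log^3(2a/\eps)))$, there is an explicit subspace of
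$\CC^q\otimes\CC^{q'}$ of dimension at least $q^2$ with the following
property.  The reduced state on $\CC^q$ of every unit vector in the
subspace is within $\eps$ of $I/q$ in trace norm.
\end{thm}

\begin{cor}\label{cor:entangled}
There is an explicit subspace of $\CC^d\otimes\CC^d$ of dimension
$d^2\exp(-O((\log\log d)^3))$ in which every unit vector has entanglement
entropy at least $\log d-O((\log\log d)^3)$.  The maximally mixed state on
this subspace has at least that much entanglement of formation, while its
mutual information is $O((\log\log d)^3)$.
\end{cor}

\subsection{Related Work}

Gaussian measurements give stable recovery with $M=O(rd)$~\cite{CP11}.
Liu~\cite{Liu11} showed that $O(rd\log^6d)$ random Pauli operators work
for all matrices at once.  Among explicit schemes, that of Forbes and
Shpilka~\cite{FS12} recovers matrices of rank at most $r$ from $O(rd)$
exact measurements.  It has no guarantee for a matrix that is only close
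to low rank.  Kech~\cite{Kec18} gives explicit measurements for positive
semidefinite matrices, with a stability constant that is not bounded in
terms of $d$.

The closest result that we know is due to Fawzi, Hayden and
Sen~\cite{FHS13}, who build on Indyk's embedding of $\ell_2$ into
$\ell_1$~\cite{Ind07}.  They construct an explicit channel, into an algebra
of dimension $d^{1+o(1)}$, that nearly preserves distances between pure
states.  This concerns matrices of rank two.  We know of no earlier
explicit stable scheme of size $rd^{1+o(1)}$ when $r$ is a power of $d$
below $d^{1-\Omega(1)}$.  Table~\ref{tab:compare} summarizes these results.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|l|l|c|}
\hline
Approach & Explicit & Matrix class & Guarantee & Size\\
\hline\hline
Gaussian \cite{CP11} & No & arbitrary &
 $\norm{E}_2\le r^{-1/2}\norm{E_{\rm opt}}_1$ & $rd$\\
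Random Pauli \cite{Liu11} & No & arbitrary &
 $\norm{E}_2\le r^{-1/2}\norm{E_{\rm opt}}_1$ & $rd\log^6d$\\
Algebraic \cite{FS12} & Yes & rank $r$ & exact data only & $rd$\\
Uncertainty relations \cite{FHS13} & Yes & pure states &
 distances preserved & $d^{1+o(1)}$\\
\hline
Theorem~\ref{thm:main} & Yes & arbitrary &
 $\norm{E}_2\le r^{-1/2}\norm{E_{\rm opt}}_1$ & $rd^{1+o(1)}$\\
Theorem~\ref{thm:fast} & Yes & arbitrary &
 $\norm{E}_1\le\norm{E_{\rm opt}}_1+\eta$ & $rd^{1+o(1)}$\\
\hline
\end{tabular}
\medskip
\caption{Here $E=X-\widehat X$ and $E_{\rm opt}=X-X_r$.  Constant factors
are omitted.}\label{tab:compare}
\end{table}

For vectors, lossless expanders replace the random hash functions
of~\cite{GSTV06}; see~\cite{BGIKS08}.  Cheraghchi and Indyk~\cite{CI17}
observed that linear condensers lead to explicit Walsh--Hadamard samples.
Our use of subspaces of Pauli operators is an analogue of that step.
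Explicit restricted isometries are a separate problem, and we do not
construct them; see~\cite{KM26} for recent progress on vectors.

Our subspaces come from Trevisan's extractor~\cite{Tre01}, which is based
on the Nisan--Wigderson generator~\cite{NW94}.  De, Portmann, Vidick and
Renner~\cite{DPVR12} proved it secure against quantum side information,
using ideas of K\"onig and Terhal~\cite{KT08}.  The step that we add is to
apply a \emph{linear} extractor of this kind to the key of the Pauli
one-time pad.  This decouples a quantum system with a seed of $O(\log^3n)$
bits at constant error, whereas unitary two-designs need $\Omega(n)$ bits;
see~\cite{BSS14} on the seed length of decoupling.  Ambainis and
Smith~\cite{AS04} earlier combined the one-time pad with small-bias sets.

\subsection{Organization}
Section~\ref{sec:sketch} describes the sketch, and
Section~\ref{sec:seed} constructs the hash functions that it needs.
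Section~\ref{sec:alg} presents the fast decoder.
Section~\ref{sec:analysis} proves Theorems~\ref{thm:main}
and~\ref{thm:fast}, and Section~\ref{sec:dimred} proves
Theorems~\ref{thm:embed} and~\ref{thm:entangled}.

\section{Sketching the Matrix}\label{sec:sketch}

The sketch resembles that of Chaining Pursuit.  It has one pass for each
dyadic scale, each pass consists of trials, and each trial combines a hash
function with a set of tests.  The difficulty is that the spikes are now
singular vectors, so there is no known basis to partition.

\subsection{Overview of the sketching process}

Let $G=\FF_2^{2n}$, with its standard symplectic form $[u,v]$.  The
Hermitian Pauli operators $P_v$, $v\in G$, satisfy $P_0=I$ and
\[
 P_uP_vP_u=(-1)^{[u,v]}P_v,\qquad \tr(P_uP_v)=d\,\delta_{uv}.
\]
The product $P_uP_v$ is a unimodular multiple of $P_{u+v}$.  For
$S\subseteq G$, let
\[
 F_SX=\frac1d\sum_{v\in S}\tr(P_vX)P_v
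\]
be the orthogonal projection onto the Pauli operators indexed by $S$.  We
write $F_0$ for $F_{\{0\}}$, and $\E$ for a uniform average.  If $W$ is a
subspace with symplectic complement $W^\perp$, then
\begin{equation}\label{eq:coset}
 F_{b+W}X=\E_{u\in W^\perp}(-1)^{[u,b]}P_uXP_u,
\end{equation}
as one checks on each $P_v$.  Hence $F_{b+W}$ does not increase the trace
norm.  The same holds on $\CC^d\otimes\CC^e$, where these maps act on the
first factor.

We \emph{hash} $X$ along a subspace $V\subseteq G$ by forming
\[
 H_VX=\E_{v\in V}P_vXP_v=F_{V^\perp}X .
\]
This takes $d^2/|V|$ measurements.  If $X$ is diagonal and the $P_v$ are
bit flips, then $H_V$ averages the entries over the cosets of $V$, which
is ordinary hashing into buckets.

\subsection{The isolation operators}

Spikes of a vector are isolated when the translates of their support are
disjoint.  For a matrix, we ask that the translates of its column space be
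nearly orthogonal.  Given $A\in\CC^{d\times t}$, form the $d\times t|V|$
matrix
\[
 A_V=|V|^{-1/2}\,[\,P_vA\,]_{v\in V}.
\]

\begin{cond}[Isolation]\label{cond:iso}
A list $\cV$ of subspaces of equal dimension is
\emph{$(t,\eps)$-isolating} if every $A\in\CC^{d\times t}$ with
$\norm{A}_2=1$ satisfies
\[
 \E_{V\in\cV}\bigl\|A_V^*A_V-|V|^{-1}I\otimes A^*A\bigr\|_1\le\eps .
\]
\end{cond}

Adding zero columns shows that the condition passes to smaller $t$.  The
list containing only $\{0\}$ always satisfies it.

Fix $\eps_0=10^{-6}$, and let $R$ be the least power of two with
$R\ge1152\,nr$.  There is one pass for each $t=1,2,4,\dots,\min(R,d)$, so
the number $K$ of passes is at most $2n$.  The trials of pass $t$ are the
members of a $(t,\eps_0)$-isolating list $\cV_t$.
Corollary~\ref{cor:iso} below supplies one with
\begin{equation}\label{eq:sizes}
 |\cV_t|\le\exp(O(\log^3n)),\qquad |V^\perp|\le td\,n^{O(1)}.
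\end{equation}

\subsection{The tests}

A multiset $\cB\subseteq G$ is \emph{$\beta$-biased} if
$|\E_{b\in\cB}(-1)^{[u,b]}|\le\beta$ for every $u\ne0$.  For
$0<\beta\le1$ there are explicit examples whose size is a power of two and
is $O(n^2/\beta^2)$~\cite{AGHP92}.  In pass $t$ we use a
$\sqrt{t/R}$-biased multiset $\cB_t$.  Thus passes with fewer buckets
receive more tests.

For each $V\in\cV_t$, each $b\in\cB_t$ and each $v\in b+V^\perp$, we
measure $\tr(P_vX)$.  If pass $t$ has $M_t$ measurements, counted with
repetition, each of them gets the weight $(d/(KM_t))^{1/2}$.  This defines
$\Phi$.  The squared weights sum to $d$, and
\begin{equation}\label{eq:norm}
 \norm{\Phi X}_2^2=\frac1K\sum_tN_t(X)^2,\qquad
 N_t(X)^2=\E_{V\in\cV_t}\E_{b\in\cB_t}|V|\,\norm{F_{b+V^\perp}X}_2^2 .
\end{equation}

\subsection{Size of the sketch}

By \eqref{eq:sizes}, we have
$M_t\le|\cV_t|\cdot O(n^2R/t)\cdot td\,n^{O(1)}$.  The scale $t$ cancels.
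Summing over the passes gives $M\le rd\exp(O(\log^3n))$.

\section{Small Seed Construction}\label{sec:seed}

\subsection{Requirements}

A \emph{state} is a positive semidefinite matrix of trace one.  We say
that a state $\rho$ on $\CC^d\otimes\CC^e$ has \emph{min-entropy at least
$h$} if $\rho\preceq2^{-h}I\otimes\sigma$ for some state $\sigma$ on
$\CC^e$.  The number $h$ may be negative.  A list $\cV$ of subspaces is
\emph{$(h,\eps)$-spreading} if
\[
 \E_{V\in\cV}\norm{F_V\rho-F_0\rho}_1\le\eps
\]
for every $e$ and every such $\rho$.  By \eqref{eq:coset}, the property
survives when each $V$ is replaced by a subspace of itself.

Spreading implies isolation.  This is an instance of the duality between
forgetful and geometry-preserving channels studied by Hayden and
Winter~\cite{HW12}.  For Pauli subspaces it is an identity.

\begin{lemma}[Spreading and Isolation]\label{lem:dual}
Let $A\in\CC^{d\times t}$ have $\norm{A}_2=1$.  Put
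$\psi=\sum_jAe_j\otimes e_j$ and $\rho=\psi\psi^*$.  Then $\rho$ has
min-entropy at least $-\log t$, and every subspace $V$ satisfies
\[
 \bigl\|A_V^*A_V-|V|^{-1}I\otimes A^*A\bigr\|_1=\norm{F_V\rho-F_0\rho}_1 .
\]
\end{lemma}
\begin{proof}
The first claim holds because $\rho\preceq t\,I\otimes(I/t)$.  Put
$C_u=A^*P_uA$.  Expanding the first factor in Pauli operators gives
$\rho=d^{-1}\sum_uP_u\otimes C_u^{T}$.  After transposing both factors,
the right side of the identity becomes
\begin{equation}\label{eq:dual}
 \frac1d\Bigl\|\sum_{u\in V\setminus\{0\}}P_u^T\otimes C_u\Bigr\|_1 .
\end{equation}

The $P_v$ with $v\in V$ span an algebra.  They are an orthonormal basis of
it for the inner product $\tr(Y^*Z)/d$.  Let $L_Z$ be the matrix, in this
basis, of right multiplication by an element $Z$ of the algebra.  The
$(v,w)$ entry of $L_{P_u}$ is $\tr(P_vP_wP_u)/d$.  Hence the $(v,w)$ block
of $\sum_{u\in V}L_{P_u}\otimes C_u$ is $A^*P_vP_wA$, and the left side of
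the identity equals
\[
 \frac1{|V|}\Bigl\|\sum_{u\in V\setminus\{0\}}L_{P_u}\otimes C_u\Bigr\|_1 .
\]
The map $Z^T\mapsto L_Z$ is a unital $*$-homomorphism.  It preserves the
normalized trace, because $L_{P_u}$ has zero diagonal for $u\neq0$.  Both
facts persist after tensoring with $M_t$.  Such a map commutes with taking
absolute values, so the last display equals \eqref{eq:dual}.
\end{proof}

\subsection{Construction}

We use the weak designs of Raz, Reingold and Vadhan~\cite{RRV02}.  For all
$\ell,m\ge1$ one can compute, in polynomial time, sets
$S_1,\dots,S_m\subseteq\{1,\dots,L\}$ of size $\ell$ such that
$L=O(\ell^2\log(2m))$ and
\begin{equation}\label{eq:design}
 \sum_{j<i}2^{|S_i\cap S_j|}\le m\qquad\text{for every $i$}.
\end{equation}

Given $0<\eps<1$, put $\beta=(\eps/8n)^2$ and
$\lambda(n,\eps)=\lceil\log(1/\beta)\rceil$.  Take a $\beta$-biased
multiset $\{b(z):z\in\{0,1\}^\ell\}$ in $G$, where
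$\ell=O(\log(2n/\eps))$.  For a seed $s\in\{0,1\}^L$, define
\[
 v_i(s)=b(s|_{S_i}),\qquad V_s=\operatorname{span}\{v_1(s),\dots,v_m(s)\}.
\]
The list consists of those $V_s$ that have dimension exactly $m$.

\subsection{Correctness}

\begin{thm}\label{thm:spread}
Let $n\ge1$, $h\le n$ and $1\le m\le n+h-\lambda(n,\eps)$.  Then the list
above is nonempty and $(h,\eps)$-spreading.  Its length is
$\exp(O(\log^3(2n/\eps)))$.
\end{thm}

We first bound the weight of a state on one pseudorandom coset.  The proof
uses the weighted Frobenius estimate familiar from privacy
amplification~\cite{Ren05,KT08}.

\begin{lemma}[One Coset]\label{lem:coset}
Let $\rho$ have min-entropy at least $h$, let $W\subseteq G$ be a subspace,
and let $\cB$ be $\beta$-biased.  Then
\[
 \E_{b\in\cB}\norm{F_{b+W}\rho}_1\le\bigl(\beta+2^{-n-h}|W|\bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
For $u\in W^\perp$, put $\omega_u=P_u\rho P_u/|W^\perp|$.  Their sum
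$\omega$ is a state, and we invert it on its support.  By
\eqref{eq:coset}, $F_{b+W}\rho=\sum_u(-1)^{[u,b]}\omega_u$.  Since
$\norm{\omega^{1/4}}_4=1$, H\"older's inequality gives
\[
 \norm{F_{b+W}\rho}_1^2
 \le\norm{\omega^{-1/4}(F_{b+W}\rho)\,\omega^{-1/4}}_2^2
 =\sum_{u,u'}(-1)^{[u+u',b]}\tr(T_u\omega_{u'}),
\]
where $T_u=\omega^{-1/2}\omega_u\omega^{-1/2}$.  The numbers
$\tr(T_u\omega_{u'})$ are nonnegative and sum to one.  After averaging over
$b$, the terms with $u\ne u'$ therefore contribute at most $\beta$.  For
the other terms, use $\sum_uT_u\preceq I$ and
$\omega_u\preceq2^{-h}(I\otimes\sigma)/|W^\perp|$.  They contribute at most
$2^{-h}d/|W^\perp|=2^{-n-h}|W|$.  Jensen's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Let $V^i$ be the span of $v_1(s),\dots,v_i(s)$, and put
\[
 \delta(s)=\sum_{i=1}^m\norm{F_{v_i(s)+V^{i-1}}\rho}_1 .
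\]
Fix $i$, and fix the bits of $s$ outside $S_i$.  As the remaining bits
vary, $v_j(s)$ takes at most $2^{|S_i\cap S_j|}$ values.  Let $W$ be the
span of all these values, over all $j<i$.  By \eqref{eq:design},
$|W|\le2^m$.

The space $W$ does not depend on the remaining bits, while $v_i(s)$ is
uniform in the biased multiset.  Since $V^{i-1}\subseteq W$, we have
$F_{v_i+V^{i-1}}=F_{v_i+V^{i-1}}F_{v_i+W}$.  So the $i$th term of
$\delta(s)$ is at most $\norm{F_{v_i+W}\rho}_1$.  By
Lemma~\ref{lem:coset}, its average is at most $\sqrt{2\beta}$.  As
$m\le2n$, we conclude that
\[
 \E_s\delta(s)\le2n\sqrt{2\beta}\le\eps/2 .
\]

If $\dim V_s<m$, then $v_i\in V^{i-1}$ for some $i$, and the corresponding
term of $\delta(s)$ equals one.  Taking $\rho=I/d$ shows that at most half
of the seeds are discarded.  For every other seed, the cosets
$v_i+V^{i-1}$ partition $V_s\setminus\{0\}$, so
$\norm{F_{V_s}\rho-F_0\rho}_1\le\delta(s)$.  The average over these seeds
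is at most $\eps$.
\end{proof}

Together with Lemma~\ref{lem:dual}, the theorem gives the lists used in
\eqref{eq:sizes}.

\begin{cor}\label{cor:iso}
There is a $(t,\eps)$-isolating list of $\exp(O(\log^3(2n/\eps)))$
subspaces of dimension $\max\{0,\,n-\lceil\log t\rceil-\lambda(n,\eps)\}$.
It can be computed in time $\exp(O(\log^3(2n/\eps)))$.
\end{cor}

\subsection{Two refinements}

Theorem~\ref{thm:main} needs nothing more.  For the other results we must
control the symplectic form on $V$.  We recall three standard facts about
Pauli operators.
\begin{itemize}
\item If $V$ is \emph{isotropic}, meaning that the form vanishes on it,
 and $\dim V=z$, then a Clifford unitary carries its operators, up to
 signs, onto the diagonal Pauli operators on the first $z$ qubits.
\item If the form is nondegenerate on $V$ and $\dim V=2a$, then a Clifford
 unitary carries its operators, up to signs, onto all Pauli operators on
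 the first $a$ qubits.
\item In both cases, linear algebra over $\FF_2$ finds a circuit for this
 unitary with $\poly(n)$ one- and two-qubit gates.
\end{itemize}
The first refinement uses the repeated halving of~\cite{Ind07,FHS13}.

\begin{prop}[Isotropic Subspaces]\label{prop:isotropic}
For $t\le d$ there is an explicit $(t,\eps_0)$-isolating list of
$\exp(O(\log^4n))$ isotropic subspaces $V$, with $d/|V|\le t\,n^{O(1)}$.
\end{prop}
\begin{proof}
Put $J=\lceil\log n\rceil+1$, $\eps=\eps_0/J$ and
$\lambda=\lambda(n,\eps)$.  Begin with the list containing only $\{0\}$.
Suppose that its members are isotropic of dimension $z$, and that the gap
$g=n-z-\lceil\log t\rceil-\lambda$ is positive.  For each member $Z$,
change basis so that $Z$ indexes the diagonal operators on the first $z$
qubits.  Apply Theorem~\ref{thm:spread} to the other $n-z$ qubits, with
$m=g$ and $h=-\log t$.  In each resulting subspace choose an isotropic
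subspace $Y$ of dimension $\lceil g/2\rceil$.  Replace $Z$ by the isotropic
spaces $Z+Y$, using the same number of them for every $Z$.  The gap drops
to $\lfloor g/2\rfloor$, so there are at most $J$ rounds.

Let $\rho=\psi\psi^*$ be as in Lemma~\ref{lem:dual}.  In the basis attached
to $Z$, write $\psi=\sum_{c\in\{0,1\}^z}e_c\otimes\psi_c$, and put
$\rho'=\sum_ce_ce_c^*\otimes\psi_c\psi_c^*$.  Regard the last $n-z$ qubits
as the first factor, and everything else as the second.  Since
$\psi_c\psi_c^*\preceq\norm{\psi_c}_2^2\,I\otimes I_t$, the state $\rho'$
has min-entropy at least $-\log t$.  Applying $F_Y$ or $F_0$ to those
$n-z$ qubits of $\rho'$ gives $F_{Z+Y}\rho$ or $F_Z\rho$, respectively.
Hence $\E_Y\norm{F_{Z+Y}\rho-F_Z\rho}_1\le\eps$.  Sum over the rounds and
apply Lemma~\ref{lem:dual}.
\end{proof}

\begin{prop}[Subsystems]\label{prop:symplectic}
There is a constant $C_0$ with the following property.  If $a\ge1$,
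$h\le n$ and $2a\le n+h-C_0\log^3(2n/\eps)$, then there is an explicit
$(h,\eps)$-spreading list of $\exp(O(\log^3(2n/\eps)))$ nondegenerate
subspaces of dimension $2a$.
\end{prop}
\begin{proof}
Let $D=\exp(O(\log^3(2n/\eps)))$ bound the length of the list in
Theorem~\ref{thm:spread}, for all $m$.  Take that list $\cV$ with
$m=2a+\lceil\log(6D)\rceil$, which is allowed when $C_0$ is large.  An
invertible linear map $g$ of $G$ preserves the bias of a multiset.  So
Theorem~\ref{thm:spread} also applies to the list of the spaces $gV$.  We
now choose $g$.

Identify $G$ with $\FF_{4^n}$, and consider the alternating forms
$B_\alpha(v,w)=\operatorname{Tr}(\alpha vw(v+w))$, where
$\operatorname{Tr}$ is the trace to $\FF_2$.  Since
$B_\alpha(v,w)=\operatorname{Tr}((\alpha^2v^4+\alpha v)w^2)$, the form is
nondegenerate on $G$ when $\alpha$ is not a cube.  At least half of all
$\alpha$ are not cubes.

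The radical of $B_\alpha$ on $V$ has
$|V|^{-1}\sum_{v,w\in V}(-1)^{B_\alpha(v,w)}$ elements.  At most $3|V|$
pairs satisfy $vw(v+w)=0$, so this number has average at most $3$ over
$\alpha$.  Exhaustive search therefore finds a non-cube $\alpha$ for which
its average over $V\in\cV$ is at most $6$.  Each radical then has at most
$6D$ elements, so $B_\alpha$ has rank at least $2a$ on each $V$.  Choose
$g$ with $[gv,gw]=B_\alpha(v,w)$, and pass to a nondegenerate subspace of
dimension $2a$ in each $gV$.
\end{proof}

\section{Matrix Approximation by Pursuit}\label{sec:alg}

This section gives the algorithm of Theorem~\ref{thm:fast}.  If $18r>d$,
we measure every Pauli operator and truncate the singular value
decomposition.  Otherwise, let $\cV$ be the list of
Proposition~\ref{prop:isotropic} with $t=18r$.  The sketch consists of the
matrices $H_VX$, $V\in\cV$.

\subsection{Overview of Algorithm}

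As in Chaining Pursuit, each pass subtracts the current estimate from the
sketch, locates what remains and estimates it.  The trials now vote on a
subspace instead of a set of positions.  Pruning within the loop follows
\cite{NT09,LB10}.

\medskip
\noindent\fbox{\parbox{0.96\textwidth}{
\centerline{\bf Algorithm: Low-Rank Pursuit}
\smallskip
Set $Z=0$.  Perform $\lceil\log(B/\eta)\rceil$ passes, and then return $Z$.
A pass has five steps.
\begin{enumerate}
\item For each $V\in\cV$, form $Y_V=H_VX-H_VZ$.
\item Let $Q_V$ project onto the top $\min(d,2r|V|)$ left singular vectors
 of $Y_V$.  Put $\bar Q=\E_VQ_V$.
\item Let $\Pi$ project onto the range of $\bar Q^{\,j}\Gamma$, where
 $\Gamma$ is a fresh $d\times16r$ complex Gaussian matrix.  Obtain $\Pi'$
 in the same way from the right singular vectors.
\item Among the matrices with $Z'=\Pi Z'\Pi'$, minimize
 $\E_V\norm{Y_V-H_VZ'}_1$ to within $\eta$.
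\item Replace $Z$ by $(Z+Z')_r$.
\end{enumerate}}}
\medskip

The exponent $j$ is a large constant multiple of $\log(d\log(B/\eta))$.

\subsection{Implementation and time costs}

Each $V$ is isotropic.  After a Clifford change of basis, $H_VX$ is block
diagonal, with $|V|$ blocks of side $k=d/|V|\le rn^{O(1)}$.  The operators
$P_v$, $v\in V$, are scalars on each block.  We compute singular vectors
block by block, so $Q_V$ commutes with these operators.

The change of basis costs $d\poly(n)$ operations per vector.  We store
$Z$, $\Pi$ and $\Pi'$ in factored form, and we use $\bar Q$ only by applying
it to vectors.  Step~4 is a Lipschitz convex problem in $O(r^2)$ variables.
By Lemma~\ref{lem:embed} below, its minimizer has trace norm at most
$4\E_V\norm{Y_V}_1$, and the analysis shows that this stays $O(B)$.  The
ellipsoid method therefore needs $\poly(r,\log(B/\eta))$ evaluations of the
objective and a subgradient.  Each evaluation costs
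$|\cV|\,d\poly(r,n)$.  This gives the running time in
Theorem~\ref{thm:fast}.

Finally, $V^\perp/V$ is a symplectic space with $k^2$ elements.  It is a
union of $k+1$ maximal isotropic subspaces, namely the lines of
$\FF_k^2$.  Hence $k+1$ orthonormal bases suffice to diagonalize the
operators measured in one trial.  This gives the stated number of bases.

\section{Analysis}\label{sec:analysis}

\subsection{Overview of the analysis}

For Theorem~\ref{thm:main}, we bound the weak norm
\[
 w(X)=\max_j\sqrt j\,\sigma_j(X),
\]
where $\sigma_1\ge\sigma_2\ge\cdots$ are the singular values.  Pass $t$
isolates the top $t$ singular vectors, and its tests reduce the
interference from the rest of $X$ by the factor $\sqrt{t/R}$.

For vectors, one can ignore the few spikes that collide.  For matrices,
removing the collisions tilts the whole singular subspace.  The tilted
subspace may then pick up errors from singular values far larger than
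$\sigma_t$.  We control this effect by using the pass at whose scale the
weak norm is attained.

\subsection{Consequences of isolation}

\begin{lemma}[Trace Norm]\label{lem:embed}
If $\cV$ is $(t,\eps)$-isolating and $X$ has rank at most $t$, then
$\E_V\norm{H_VX}_1\ge(1-\eps)\norm{X}_1$.
\end{lemma}
\begin{proof}
Normalize so that $\norm{X}_1=1$.  Write $X=AC^*$ with $A^*A=C^*C$ and
$\norm{A}_2=\norm{C}_2=1$.  Then $H_VX=A_VC_V^*$.  The matrices
$S=A_V^*A_V$ and $T=C_V^*C_V$ are states.  By the polar decomposition and
the Powers--St{\o}rmer inequality
$\norm{S^{1/2}-T^{1/2}}_2^2\le\norm{S-T}_1$,
\[
 \norm{H_VX}_1=\norm{S^{1/2}T^{1/2}}_1\ge\tr(S^{1/2}T^{1/2})
 \ge1-\tfrac12\norm{S-T}_1 .
\]
Condition~\ref{cond:iso} compares $S$ and $T$ with the same matrix, so
$\E_V\norm{S-T}_1\le2\eps$.
\end{proof}

\begin{lemma}[Collisions]\label{lem:collide}
Let $\cV$ be $(t,\eps)$-isolating, and let $U\in\CC^{d\times t}$ have
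orthonormal columns.
\begin{enumerate}
\item There are orthogonal projections $O_V$ with
 $\E_V\norm{O_VU}_2^2\le2\eps t$ such that $\widetilde U=(I-O_V)U$
 satisfies $\sum_{v\in V}P_v\widetilde U\widetilde U^*P_v\preceq2I$.
\item Suppose that each $Q_V$ is an orthogonal projection of rank at most
 $k|V|$ that commutes with all $P_v$, $v\in V$.  Then
 $\E_V\norm{Q_VU}_2^2\le k+\eps t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\Lambda=\sum_{v\in V}P_vUU^*P_v$ and $A=U/\sqrt t$.  Let
$\kappa_1,\dots,\kappa_{t|V|}$ be the eigenvalues of $t|V|A_V^*A_V$.  Apart
from zeros, they are the eigenvalues of $\Lambda$.
Condition~\ref{cond:iso} says that
\[
 \E_V\sum_j|\kappa_j-1|\le\eps t|V| .
\]
If a projection $Q$ commutes with the $P_v$, then
$|V|\,\norm{QU}_2^2=\tr(Q\Lambda)$.  This is at most
$\operatorname{rank}Q+\sum_j|\kappa_j-1|$, which proves (2).

For (1), let $O_V$ be the spectral projection of $\Lambda$ for
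$(2,\infty)$.  It commutes with the $P_v$, because $\Lambda$ does.  Thus
$|V|\,\norm{O_VU}_2^2=\sum_{\kappa_j>2}\kappa_j\le2\sum_j|\kappa_j-1|$.
The sum in (1) equals $(I-O_V)\Lambda(I-O_V)\preceq2I$.
\end{proof}

\subsection{Combining the passes}

\begin{prop}[One Pass]\label{prop:pass}
For every pass $t$ of the sketch $\Phi$, and every $X\in M_d$,
\[
 \sum_{j\le t}\sigma_j(X)\le
 \sqrt t\,\Bigl(\frac{w(X)}5+\frac{2\norm{X}_1}{\sqrt R}
 +\sqrt2\,N_t(X)\Bigr).
\]
\end{prop}
\begin{proof}
Let the columns of $U$ and $W$ be the top $t$ left and right singular
vectors of $X$.  The sum on the left is $\langle UW^*,X\rangle$, where
$\langle Y,X\rangle=\tr(Y^*X)$.  For $V\in\cV_t$, let
$\widetilde U=(I-O_V)U$ and $\widetilde W=(I-O'_V)W$ be given by
Lemma~\ref{lem:collide}(1).  Put $Y=\widetilde U\widetilde W^*$.

\emph{The cost of removing collisions.}  We have
\[
 UW^*-Y=(O_VU)\widetilde W^*+U(O'_VW)^* .
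\]
Let $E$ be either summand.  It has rank at most $t$ and operator norm at
most one, and $\E_V\norm{E}_2^2\le2\eps_0t$.  Hence
$\E_V\norm{E}_1\le t\sqrt{2\eps_0}$.  By von Neumann's trace inequality,
\[
 |\langle E,X\rangle|\le w(X)\sum_j\frac{\sigma_j(E)}{\sqrt j}
 \le w(X)\int_0^{\norm{E}_1}\frac{dx}{\sqrt x}=2w(X)\norm{E}_1^{1/2}.
\]
The second step uses $\sigma_j(E)\le1$.  Therefore
\begin{equation}\label{eq:tilt}
 \E_V|\langle UW^*-Y,X\rangle|\le4(2\eps_0)^{1/4}\sqrt t\,w(X)
 \le\tfrac15\sqrt t\,w(X).
\end{equation}

\emph{The interference.}  For unit vectors $x$ and $y$, the
Cauchy--Schwarz inequality and Lemma~\ref{lem:collide}(1) give
\[
 \sum_{v\in V}|\langle P_vYP_v,xy^*\rangle|
 \le\sum_{v\in V}\norm{\widetilde U^*P_vx}_2\,\norm{\widetilde W^*P_vy}_2\le2 .
\]
By the singular value decomposition, every matrix $X'$ then satisfies
\begin{equation}\label{eq:load}
 \sum_{v\in V}|\langle P_vYP_v,X'\rangle|\le2\norm{X'}_1 .
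\end{equation}
For $b\in\cB_t$, put $Y_b=\sum_{v\in V}(-1)^{[v,b]}P_vYP_v$.  In the
average of $Y_b$ over $b$, the term $v=0$ is $Y$.  Every other term has a
coefficient of magnitude at most $\sqrt{t/R}$.  By \eqref{eq:load},
\begin{equation}\label{eq:interf}
 |\langle Y,X\rangle|\le2\sqrt{t/R}\,\norm{X}_1+\E_b|\langle Y_b,X\rangle| .
\end{equation}

\emph{The measured part.}  The matrix $Y_b$ has operator norm at most $2$,
by \eqref{eq:load}, and trace norm at most $t|V|$.  So
$\norm{Y_b}_2^2\le2t|V|$.  By \eqref{eq:coset}, it lies in the range of
$F_{b+V^\perp}$.  Hence
\begin{equation}\label{eq:measured}
 \E_V\E_b|\langle Y_b,X\rangle|
 \le\sqrt{2t|V|}\;\E_V\E_b\norm{F_{b+V^\perp}X}_2\le\sqrt{2t}\,N_t(X).
\end{equation}
Now combine \eqref{eq:tilt}, \eqref{eq:interf} and \eqref{eq:measured}.
\end{proof}

\begin{prop}[All Passes]\label{prop:all}
Every $X\in M_d$ satisfies
\[
 \norm{X}_2\le\frac{\norm{X}_1}{6\sqrt r}+6n\norm{\Phi X}_2 .
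\]
\end{prop}
\begin{proof}
Let $j$ attain the maximum that defines $w=w(X)$.  If $j>R$, then
$w\le\norm{X}_1/\sqrt R$.  Otherwise there is a pass $t$ with $j\le t<2j$,
and
\[
 \sum_{i\le t}\sigma_i\ge j\sigma_j=w\sqrt j\ge w\sqrt{t/2}.
\]
Since $1/\sqrt2-1/5>1/2$, Proposition~\ref{prop:pass} gives
$w\le4\norm{X}_1/\sqrt R+3N_t(X)$.  By \eqref{eq:norm}, in both cases
\[
 w\le4\norm{X}_1/\sqrt R+3\sqrt{2n}\,\norm{\Phi X}_2 .
\]
Finally, $\norm{X}_2^2\le w^2(1+\ln d)\le2nw^2$ and
$4\sqrt{2n/R}\le1/(6\sqrt r)$.
\end{proof}

\subsection{Robustness}

The passage from Proposition~\ref{prop:all} to recovery is the standard
one~\cite{RFP10}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $E=\widehat X-X$ and $\tau=\norm{X-X_r}_1$.  Then
$\norm{\Phi E}_2\le2\eta$.  Let $\Pi$ and $\Pi'$ project onto the left and
right singular spaces of $X_r$.  Put $E'=(I-\Pi)E(I-\Pi')$ and $E''=E-E'$.
The matrix $E''$ has rank at most $2r$, and $\norm{E''}_2\le\norm{E}_2$.
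By minimality,
\[
 \norm{X_r}_1+\tau\ge\norm{X+E}_1
 \ge\norm{X_r}_1+\norm{E'}_1-\norm{E''}_1-\tau .
\]
Thus $\norm{E}_1\le2\norm{E''}_1+2\tau\le2\sqrt{2r}\,\norm{E}_2+2\tau$.
Proposition~\ref{prop:all} now gives
\[
 \norm{E}_2\le\frac{\sqrt2}{3}\norm{E}_2+\frac{\tau}{3\sqrt r}+12n\eta .
\]
Since $\sqrt2/3<1/2$, the theorem follows.
\end{proof}

\subsection{Pursuit and pruning}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Section~\ref{sec:alg} accounts for the costs.  Consider one pass, and write
$\eps=\eps_0$, $\tau=\norm{X-X_r}_1$ and $E=X_r-Z$.  The residual $E$ has
rank at most $2r$, and $\norm{Y_V-H_VE}_1\le\tau$.  We claim that
\begin{equation}\label{eq:locate}
 \norm{E-\Pi E\Pi'}_1\le10\sqrt\eps\,\norm{E}_1+2\tau/\eps .
\end{equation}
This is trivial unless $\tau<\eps\norm{E}_1$, which we now assume.

\emph{The votes contain the residual.}  The rank of $H_VE$ is at most
$2r|V|$.  Hence $\norm{(I-Q_V)Y_V}_1\le\tau$, and
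$\norm{(I-Q_V)H_VE}_1\le2\tau$.  Let $\rho=(EE^*)^{1/2}/\norm{E}_1$.  By
the Cauchy--Schwarz inequality, and since $H_V(Q_VE)=Q_VH_VE$,
\[
 \norm{E}_1\sqrt{\tr(Q_V\rho)}\ge\norm{Q_VE}_1\ge\norm{Q_VH_VE}_1
 \ge\norm{H_VE}_1-2\tau .
\]
Average over $V$ and use Lemma~\ref{lem:embed}.  We obtain
$\tr(\bar Q\rho)\ge(1-3\eps)^2\ge1-6\eps$.  Let $\Pi_0$ be the spectral
projection of $\bar Q$ for $[1/2,1]$.  Since
$I-\Pi_0\preceq2(I-\bar Q)$, the same Cauchy--Schwarz bound gives
$\norm{(I-\Pi_0)E}_1\le\sqrt{12\eps}\,\norm{E}_1$.

\emph{Few directions receive many votes.}  Apply
Lemma~\ref{lem:collide}(2) to the top $16r$ eigenvectors of $\bar Q$.  It
shows that all eigenvalues from the $16r$th onward are at most
$1/8+\eps<1/4$.  Write $\Gamma$ in the eigenbasis of $\bar Q$, with first
$16r$ rows $\Gamma_1$ and remaining rows $\Gamma_2$.  Given a unit vector
$x$ in the range of $\Pi_0$, choose $c$ so that $\bar Q^{\,j}\Gamma c$
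agrees with $x$ in the first $16r$ coordinates.  This is possible with
$\norm{c}_2\le2^j\norm{\Gamma_1^{-1}}_\infty$.  Hence
\[
 \norm{(I-\Pi)\Pi_0}_\infty
 \le2^{-j}\norm{\Gamma_2}_\infty\norm{\Gamma_1^{-1}}_\infty .
\]
The Gaussian factors are at most $\poly(d/\delta)$ with probability
$1-\delta$.  By our choice of $j$, with probability at least $1-d^{-3}$
this bound is at most $\sqrt\eps$ in every execution of Step~3.  Then
$\norm{(I-\Pi)E}_1\le5\sqrt\eps\,\norm{E}_1$.  The same holds on the right,
which proves \eqref{eq:locate}.

\emph{Estimation and pruning.}  The objective of Step~4 differs from
$\E_V\norm{H_V(E-Z')}_1$ by at most $\tau$, and $\Pi E\Pi'$ is feasible.
The rank of $E-Z'$ is at most $18r$, so Lemma~\ref{lem:embed} gives
\[
 \tfrac12\norm{E-Z'}_1\le\E_V\norm{H_V(E-Z')}_1
 \le\norm{E-\Pi E\Pi'}_1+2\tau+\eta .
\]
The matrix $(Z+Z')_r$ is at least as close to $Z+Z'$ as $X_r$ is.  Hence
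\[
 \norm{X_r-(Z+Z')_r}_1\le2\norm{E-Z'}_1
 \le40\sqrt\eps\,\norm{E}_1+O(\tau+\eta).
\]
Since $40\sqrt\eps<1/2$ and initially $\norm{E}_1\le B$, the final residual
is $O(\tau+\eta)$.
\end{proof}

\section{Dimension Reduction and Entangled Subspaces}\label{sec:dimred}

Let $V_1,\dots,V_D$ be a list from Proposition~\ref{prop:symplectic}.  Let
$U_s$ be a Clifford unitary that carries the operators of $V_s$ onto those
of the first $a$ qubits.  The last two theorems come from discarding these
qubits and from keeping them.

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Take $h=-\log r$, and let $a$ be as large as
Proposition~\ref{prop:symplectic} allows.  If no $a\ge1$ is allowed, the
identity map already meets the bound on $d'$.  Otherwise define
\[
 \Psi(X)=\frac1D\bigoplus_{s=1}^D\tr_{[a]}(U_sXU_s^*),
\]
where $\tr_{[a]}$ is the partial trace over the first $a$ qubits.  This map
is completely positive and preserves the trace.  Its output has side
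$d'=Dd/2^a$, which obeys the stated bound.  Since
\[
 U_s(H_{V_s}X)U_s^*=2^{-a}I\otimes\tr_{[a]}(U_sXU_s^*),
\]
we have $\norm{\Psi(X)}_1=\E_s\norm{H_{V_s}X}_1\le\norm{X}_1$.  The list is
$(r,\eps)$-isolating by Lemma~\ref{lem:dual}, so Lemma~\ref{lem:embed}
gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entangled}]
Take $h=0$, and let $n$ be the least integer with
$n\ge2a+C_0\log^3(2n/\eps)$.  Then $n=2a+O(\log^3(2a/\eps))$.  The map
\[
 \psi\longmapsto D^{-1/2}\sum_{s=1}^DU_s\psi\otimes e_s
\]
is an isometry from $\CC^{2^n}$ into $\CC^q\otimes\CC^{q'}$.  Here $\CC^q$
consists of the first $a$ qubits, and $q'=2^{n-a}D$.  Its range has
dimension $2^n\ge q^2$.

For a unit vector $\psi$, let $\rho_s$ be the reduced state of $U_s\psi$ on
the first $a$ qubits.  Then
\[
 \norm{\rho_s-I/q}_1=\norm{F_{V_s}(\psi\psi^*)-F_0(\psi\psi^*)}_1 .
\]
The state $\psi\psi^*$ has min-entropy at least zero, so these distances
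have average at most $\eps$.  The reduced state of the image of $\psi$ is
$\E_s\rho_s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entangled}]
We may assume that $d$ is large.  Take $\eps=1/\log d$, and let $q$ be the
largest power of two for which the bound on $q'$ is at most $d$.  Then
$\log q=\log d-O((\log\log d)^3)$.  By Fannes' inequality, each reduced
state has entropy at least $\log q-O(1)$.  Every decomposition of the
maximally mixed state on the subspace uses only vectors of that subspace,
which bounds its entanglement of formation.  Its mutual information is at
most $2\log d-2\log q$.
\end{proof}

\section{Conclusions}

We have given explicit measurements, uniform over all matrices, that
recover a nearly rank-$r$ matrix stably.  Their number is within a factor
$d^{o(1)}$ of the minimum for every $r$.  The same hash functions give
dimension reduction in the trace norm and highly entangled subspaces,
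again with the best possible exponents.

Three problems remain.  First, our overhead $\exp(O((\log\log d)^3))$
exceeds the polylogarithmic overhead of random Pauli measurements.  The
excess comes only from the seed length in Theorem~\ref{thm:spread}, and a
list of length $\poly(n)$ there would remove it.  Second, the fast decoder
uses randomness to find eigenvectors, and we have not tried to reduce the
power of $r$ in its running time.  Third, we do not know an explicit
restricted isometry of comparable size for the Frobenius norm.

\end{document}
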